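\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ee}{\mathbf e}
\newcommand{\nn}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\stsys}{stsys}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

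\title{Stable norms and minimal foliations\\ in every direction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A flat torus is foliated by minimal hypersurfaces in every direction.
V.~Bangert asked whether this property characterizes flat tori.
Counterexamples depending on a single coordinate were recently found by
F.~Marques, A.~Neves and A.~Sun, and by H.~Nguyen. We determine all metrics
near a flat one for which every primitive class is represented by a fibration
with minimal fibers. In every dimension $n\ge3$, each conformal class near the
flat class contains such a metric, and near the flat metric it is unique up to
scale. It has a minimal foliation conjugate to a linear one in every real
direction, with no Diophantine condition. Its stable norm in codimension one is
of class $C^{1,1}$ and uniformly convex.
\end{abstract}

\section{Introduction}

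The stable norm $\|h\|$ of a real homology class $h$ of a closed oriented
Riemannian $n$-manifold is the infimum of the volumes of the real cycles in
$h$. In codimension one, H.~Federer \cite{Fe} showed that for an integer class
nothing is lost by using integer cycles. For this reason the ordinary systole
appears in the optimal inequality
\[
\stsys_1(g)\,\sys_{n-1}(g)\le\gamma'_{b_1}\vol_n(g)
\]
of V.~Bangert and M.~Katz \cite{BK1}, where $\gamma'_{b_1}$ is the
Berg\'e--Martinet constant. Equality forces a Riemannian submersion with
minimal fibers onto a flat torus \cite{BK2}. Every primitive class of
codimension one is then swept out by minimal hypersurfaces. The present paper
is about this last property.

\begin{definition}\label{def}
A smooth metric on a torus $T$ is \emph{totally foliated} if every primitive
class in $H^1(T,\ZZ)$ is represented by a smooth fibration $T\to\RR/\ZZ$ whose
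fibers are minimal hypersurfaces.
\end{definition}

The fibers are calibrated by their unit normal field, so they realize the
stable norm.

For an arbitrary metric on a torus, the theory initiated by J.~Moser
\cite{Mo2} provides a lamination by minimizing hypersurfaces in each direction,
cf.~\cite{Ba2,CL}. These laminations usually have gaps, and a gap in a rational
direction produces a corner of the stable norm \cite{Se,AB,CGN}. Moser's
stability theorem \cite{Mo3} shows that a foliation of \emph{Diophantine}
direction survives small perturbations. A foliation of rational direction can
be destroyed by an arbitrarily small one.

For $n=2$ a totally foliated metric is flat, by E.~Hopf's theorem on tori
without conjugate points, cf.~\cite{Ho,Ba1}. D.~Burago and S.~Ivanov \cite{BI}
extended Hopf's theorem on geodesics to all dimensions. In his address to the
International Congress of 1994, Bangert \cite{Ba2} asked whether the same
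rigidity holds for minimal hypersurfaces. In 2026, F.~Marques, A.~Neves and
A.~Sun \cite{MNS} and H.~Nguyen \cite{Ng} showed that it fails for $n\ge3$.
They use explicit metrics that depend on one coordinate, for which the minimal
surface equation can be integrated. For $n=3$ some of these even have the
stable norm of a flat metric.

Our aim is to find all totally foliated metrics near a flat one. Symmetry turns
out to play no role. The two-dimensional statement that extends to higher
dimensions is the uniformization theorem: there is one such metric in each
conformal class.

\section{Statement of main results}

Let $T=\RR^n/L$, $n\ge3$, with its flat metric $g_0$. We write $|\cdot|_m$ for
the $C^m$-norm. A \emph{function of direction} $b$, where $b\in\RR^n$ is a unit
vector, is a function $u=b\cdot x+\varphi(x)$ on $\RR^n$ with $\varphi$
periodic. If $\varphi$ is $C^1$-small, the level sets of $u$ define a foliation
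of $T$, which the diffeomorphism $x\mapsto x+\varphi(x)b$ takes to a linear
foliation.

In the following statements $R$ is any sufficiently large integer, and $\eta>0$
is any number that is sufficiently small in terms of $L$ and $R$.

\begin{theorem}\label{A}
There is a $C^\infty$-neighborhood $\mathcal U$ of $g_0$ such that every
$\bar g\in\mathcal U$ is conformal to a smooth, totally foliated metric $g$ with
$|g-g_0|_R\le\eta$. Moreover, for every unit vector $b$ there is a function
$u_b=b\cdot x+\varphi_b$ of direction $b$, with $|\varphi_b|_{R-1}\le\eta$,
whose level sets are minimal for $g$.
\end{theorem}

\begin{theorem}\label{B}
In the situation of Theorem \ref{A}, every totally foliated metric $g'$ that is
conformal to $\bar g$ and satisfies $|g'-g_0|_R\le\eta$ is a constant multiple
of $g$.
\end{theorem}

So, near a flat metric and up to scale, totally foliated metrics correspond
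bijectively to conformal classes. Theorem \ref{A} can also be read as a
complement to Moser's stability theorem: after one conformal change, the same
for all directions, \emph{all} linear foliations survive.

\begin{corollary}\label{C}
Let $g$ be as in Theorem \ref{A}. Every tangent hyperplane of $T$ is tangent to
exactly one leaf of the foliations defined by the $u_b$. The stable norm on
$H_{n-1}(T,\RR)$ is uniformly convex, and is of class $C^{1,1}$ away from the
origin.
\end{corollary}

\begin{corollary}\label{D}
Arbitrarily $C^R$-close to $g_0$ there are totally foliated metrics without
nonzero Killing fields. Every germ of an $n$-dimensional Riemannian metric is
conformal to a germ of a totally foliated metric on $T$.
\end{corollary}

\begin{remark}
The following count explains why one free function is the right number.
Linearize the minimal surface equation for the direction $b$ at $g_0$, and let
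$h$ be the variation of the metric. The Laplacian of the leaves vanishes on the
Fourier mode $\xi\ne0$ only if $b$ is parallel to $\xi$. In that case the
equation is solvable exactly when $\tr\big(\hat h(\xi)|_{\xi^\perp}\big)=0$.
This is one scalar condition for each mode, and it determines the conformal
factor to first order.
\end{remark}

The closest relative of Theorem \ref{A} is the construction of Zoll families of
minimal hypersurfaces on spheres by L.~Ambrozio, F.~Marques and A.~Neves
\cite{AMN}, which extends V.~Guillemin's construction of Zoll surfaces
\cite{Gu}. From these works we take the plan of combining a Newton iteration
with the inversion of a Radon transform. On the torus there are two new
difficulties. The leaves have unbounded size, so small divisors appear. Also,
$u_b$ is in general discontinuous in $b$ at the rational directions, so the
Radon transform has a discontinuous phase. We treat both difficulties by a
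normal form near rational directions.

The use of Dirichlet's theorem in place of a Diophantine condition goes back to
P.~Lochak \cite{Lo}, see also \cite{BF}. The approximation of smooth data by
analytic data is Moser's \cite{Mo1}. Lemma \ref{comp} is in the spirit of the
energy estimates of \cite{Mo3} and \cite{EG}.

Our results are local, and we do not know the answer to the following.

\begin{question}
Does every conformal class on $T$ contain a totally foliated metric?
\end{question}

Section 3 contains analytic preliminaries. Directions close to a rational
direction are studied in section 4, and the Radon transform in section 5. We
prove Theorem \ref{A} in section 6, the corollaries in section 7, and Theorem
\ref{B} in section 8.

\section{Some analytic preliminaries}

We normalize $\vol(g_0)=1$, identify $H^1(T,\ZZ)$ with the dual lattice
$\Gamma=L^*$, and put $\ee(s)=e^{2\pi is}$. Unless stated otherwise, positive
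constants $c,C$ depend only on $L$ and on the orders of differentiation in use.

Let $k\in\Gamma$ be primitive. The component $\xi^\perp$ of
$\xi\in\Gamma\setminus\ZZ k$ orthogonal to $k$ satisfies
\begin{equation}\label{gap}
|\xi^\perp|=|\xi\wedge k|/|k|\ge c/|k|.
\end{equation}
By Dirichlet's theorem, for every unit vector $b$ and every $Q\ge C$ there is a
primitive $k$ with
\begin{equation}\label{dir}
|k|\le Q,\qquad \big|b-k/|k|\big|\le C|k|^{-1}Q^{-1/(n-1)}.
\end{equation}

For a periodic function $f$, holomorphic on the strip
$|\operatorname{Im}x|<\rho$, let $|f|_{m,\rho}$ be its $C^m$-norm on the strip.
We put $|f|_{m,0}=|f|_m$. Given an integer $s\ge0$ and numbers $0<\sigma\le1$,
$\rho\ge0$, we also use the Banach algebra norm
\[
[f]=\sum_{\xi\in\Gamma}|\hat f(\xi)|\,(1+\sigma|\xi|)^s e^{2\pi\rho|\xi|}.
\]
It satisfies
\begin{equation}\label{norms}
|f|_{s,\rho}\le C\sigma^{-s}[f],\qquad
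[f]\le C\big(|f|_{n+1,\rho}+\sigma^s|f|_{s+n+1,\rho}\big).
\end{equation}

For a metric $g$ put
\[
F(x,p)=\big(\det g\cdot g^{ij}p_ip_j\big)^{1/2},\qquad E(g,u)=\dv F_p(x,du).
\]
The level sets of $u$ are minimal if and only if $E(g,u)=0$. Both $F(x,du)$ and
$E(g,u)$ transform as densities under changes of coordinates. Multiplying $g$
by $(1+\mu)^{2/(n-1)}$ multiplies $F$ by $1+\mu$.

Let $u=a\cdot x+\varphi$ have direction $a$. We call $\Phi(x)=x+\varphi(x)a$
the \emph{$u$-coordinates}. In these coordinates $u$ is the linear function
$t=a\cdot x$. Suppose $|\varphi|_{1,\rho}$ is small. Since $\varphi$ is real on
$\RR^n$, both $\Phi$ and $\Phi^{-1}$ map the strip of width $\rho'/2$ into the
strip of width $\rho'$, for all $\rho'\le\rho$. In $u$-coordinates,
$|g-g_0|_{m,\rho/2}$ is at most $C(|g-g_0|_{m,\rho}+|\varphi|_{m+1,\rho})$ as
long as these norms are bounded. In general it is bounded by a polynomial in
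them.

We write $\partial=a\cdot\nabla$, and $D$ for the gradient along $a^\perp$. If
$w\perp a$ and $v$ is periodic, the differential of $(a+w)\cdot x+v$ is
$(1+\partial v)(a+q)$, where
\[
q=\frac{w+Dv}{1+\partial v}.
\]
Put $f(x,q)=F(x,a+q)$. By Euler's identity, $F_p(x,a+q)=f_q+(f-q\cdot f_q)a$.
Hence
\begin{equation}\label{eq}
E\big(g,(a+w)\cdot x+v\big)-E(g,a\cdot x)=D\cdot A-\partial B,
\end{equation}
where
\begin{align*}
A&=f_q(x,q)-f_q(x,0)=\cA(x,q)\,q,\\
B&=q\cdot f_q(x,q)-f(x,q)+f(x,0)=\tfrac12\,\cB(x,q)\,q\cdot q .
\end{align*}
The matrices $\cA$ and $\cB$ are analytic functions of $(g(x),q)$ and equal the
identity at $(g_0,0)$. We put $\cA_0=\cA(x,0)$. It will be essential that $B$
is quadratic in $q$.

\begin{lemma}\label{comp}
For each $r>n$ there is $c_0>0$ with the following property. Let
$u=a\cdot x+\varphi$ and $u'=a'\cdot x+\varphi'$ have directions $a$ and $a'$.
Assume that $|g-g_0|_{r+2}$, $|\varphi|_{r+2}$, $|\varphi'|_{r+2}$ and $|a-a'|$
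are at most $c_0$, and that $|E(g,u)|_r,|E(g,u')|_r\le\delta$. In
$u$-coordinates write $u'/(a\cdot a')=(a+w)\cdot x+v$. Then
\[
|Dv|_{r-n}\le\tfrac12|w|+C\sqrt\delta .
\]
\end{lemma}

\begin{proof}
We have $|v|_{r+2}\le Cc_0$. Take the scalar product of \eqref{eq} with $v$ in
the Sobolev space $H^r$. This gives
$\langle A,Dv\rangle=\langle B,\partial v\rangle+O(\delta)$. Now
$A=(I+O(c_0))(w+Dv)$, with the error measured in $C^r$, and
$\langle w,Dv\rangle=0$. Since $H^r$ is an algebra,
$\|B\|_{H^r}\le C\|w+Dv\|_{H^r}^2$. Therefore
\[
\|Dv\|_{H^r}^2\le Cc_0\big(|w|^2+\|Dv\|^2_{H^r}\big)+C\delta ,
\]
and the Sobolev inequality finishes the proof.
\end{proof}

Suppose now that $a=k/|k|$ with $k$ primitive. A periodic function depends only
on $t$ exactly when its frequencies lie in $\ZZ k$. We call it
\emph{nonresonant} if it has no frequency in $\ZZ k$. Let $\Pi$ be the
projection onto the frequencies in $\ZZ k\setminus\{0\}$. Let $|D|^{-1}$ be the
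Fourier multiplier that equals $(2\pi|\xi^\perp|)^{-1}$ off $\ZZ k$ and $0$ on
$\ZZ k$, and let $J=D|D|^{-1}$. For the norm $[\,\cdot\,]$, the operator $J$ is
bounded by $C$, and $|D|^{-1}$ by $C|k|$, cf.~\eqref{gap}. The operator
\begin{equation}\label{cell}
\cL z=-J\cdot(\cA_0Jz)
\end{equation}
on nonresonant functions differs from the identity by $O([g-g_0])$. If
$[g-g_0]\le c$, it has an inverse of norm at most $2$.

\section{Directions close to a rational direction}

The next lemma tilts a foliation of rational direction, with almost no change
of its mean curvature. The constants do not depend on $k$, $N$, $\sigma$ or
$\rho$.

\begin{lemma}\label{tilt}
Let $k$ be primitive, $a=k/|k|$, $N\ge1$ and $\eps_*=c/(|k|N)$. Assume
$\tau=[g-g_0]\le c$. For every unit vector $\omega\perp a$ and every real
$\eps$ with $|\eps|\le\eps_*$ there is a real trigonometric polynomial
$v=v(x;\omega,\eps)$ with the following properties.
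\begin{enumerate}
\item[(i)] $[v]\le C\tau\big(|k|^{-1}+|\eps||k|\big)$ and
$[Dv]\le C\tau|\eps|$. With the same bounds, $v$ extends holomorphically to
complex $|\eps|\le\eps_*$ and to complex $\omega\perp a$ within distance $c$ of
the real unit sphere.
\item[(ii)] For $w=\eps\omega$ and $m<s$,
\[
\big|E(g,(a+w)\cdot x+v)-E(g,a\cdot x)\big|_{m,\rho/2}
\le C\sigma^{-s}N^{m+1-s}e^{-\pi\rho N}.
\]
\item[(iii)] Let $\sigma=1$ and $\rho=0$. At $\eps=0$ we have $v=v_0(t;\omega)$
and
\[
\partial_\eps v=v_1(t;\omega)+\omega\cdot\chi(x)+\varrho ,
\]
where $v_1=\Pi\partial_\eps v$. The $a^\perp$-valued function $\chi$ is
independent of $\omega$, and $[\chi]\le C|k|$, $[D\chi]\le C\tau$, and
$|\varrho|_m\le C|k|N^{m-s}$ for $m\le s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q_N$ be the truncation to frequencies $|\xi|\le N$, and let
$P=\eps\,\partial|D|^{-1}Q_N$. The norm of $P$ is at most $C|\eps||k|N$. We
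look for
\[
v=\partial^{-1}\Pi z+\eps|D|^{-1}z ,
\]
where $z=Q_Nz$ has mean zero. Then $q=\eps q_*$, $A=\eps A_*$ and
$B=\eps^2B_*$, with
\[
q_*=\frac{\omega+Jz}{1+\Pi z+Pz},\qquad A_*=\cA(x,\eps q_*)q_*,\qquad
B_*=\tfrac12\cB(x,\eps q_*)q_*\cdot q_* .
\]
Consider the map
\[
\cG(z)=Q_N\big(-\Pi B_*-J\cdot A_*+PB_*\big).
\]
It is holomorphic and bounded by $C$ as long as $[z]$, $[g-g_0]$, $|\eps||k|N$
and the distance of $\omega$ from the real sphere are less than a fixed
constant. For $g=g_0$ we have $\cG(0)=0$, since $A_*$ and $B_*$ are then
constant. If also $\eps=0$ and $\omega$ is a real unit vector, the derivative
of $\cG$ at $0$ is
\[
z\mapsto-\Pi(\omega\cdot Jz-\Pi z)-J\cdot(Jz-\omega\,\Pi z)=z .
\]
By Cauchy's estimates, $z\mapsto z-\cG(z)$ is a contraction on a ball of fixed
radius, and $[\cG(0)]\le C\tau$. So $\cG$ has a zero with $[z]\le C\tau$. It is
holomorphic in $(\omega,\eps)$, and real for real parameters. This gives (i).

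The part of the equation $\cG(z)=0$ with frequencies in $\ZZ k$ says that
$Q_N\Pi B_*=0$. The remaining part then says that
$Q_N(D\cdot A_*-\eps\,\partial B_*)=0$. So the right side of \eqref{eq} has
only frequencies $|\xi|>N$. As $[A],[B]\le C$, this gives (ii).

For (iii), let $z$ be the solution at $\eps=0$. There $v=\partial^{-1}\Pi z$,
and the nonresonant part of $\partial_\eps v$ is $|D|^{-1}z$. The symbol of $J$
depends only on $\xi^\perp$, so $J$ commutes with multiplication by functions
of $t$. Hence
\[
J\cdot(\cA_0\omega)-\cL(z-\Pi z)=(1+\Pi z)\,J\cdot A_*
=(1+\Pi z)(1-Q_N)J\cdot A_* .
\]
In the algebra norm of order $m\le s$, the right side is $O(N^{m-s})$. So we
can take $\omega\cdot\chi=|D|^{-1}\cL^{-1}J\cdot(\cA_0\omega)$.
\end{proof}

Note that $v_0$ depends on $\omega$. This is the discontinuity mentioned in
section 2.

\section{A right inverse for the Radon transform}

Put $\gamma=1/(100n)$. Let $r$ be the largest even integer with $2r+n+2\le R$.
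We assume that $r\ge10^4n^2$, and that $\eta$ is much smaller than the constant
$c_0$ of Lemma \ref{comp}.

\begin{definition}
A \emph{$K$-system} consists of a metric $g$ and, for each primitive $k$ with
$|k|\le K$, a function $u_k$ of direction $k/|k|$ with periodic part
$\varphi_k$, such that
\[
u_{-k}=-u_k,\qquad |g-g_0|_R\le\eta,\qquad|\varphi_k|_R\le\eta,\qquad
|E(g,u_k)|_r\le K^{-6}.
\]
\end{definition}

If $\xi$ is a positive multiple of $k$ we put $u_\xi=u_k$ and
\[
S_\xi=|\xi|u_\xi,\qquad Y_\xi=F(x,du_\xi)\,\ee(S_\xi),\qquad
\cR_\xi\mu=\int_T\mu\,\overline{Y_\xi}\,dx .
\]
Thus the $\cR_\xi\mu$ are the Fourier coefficients of the integrals of $\mu$
over the closed leaves.

Let $\vartheta=\Lambda^{\gamma-1}$. A \emph{cell} of scale $\Lambda$ and size
$H$ is the set of $\xi\in\Gamma$ with $\Lambda/H\le|\xi|\le\min(H\Lambda,K)$
whose directions lie within $H\vartheta$ of a given unit vector. It has
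$O(\Lambda^{1+(n-1)\gamma})$ elements.

\begin{lemma}\label{local}
Fix $H$. Let $\cC$ be a nonempty cell of size $H$ and of sufficiently large
scale $\Lambda$. There is a function $\beta$ with $|\beta|_r\le C$ such that
the matrix $\big(\cR_\xi(\beta\,\ee(S_{\xi'}))\big)_{\xi,\xi'\in\cC}$ differs
from the identity by $O(\Lambda^{-1/4})$ in operator norm.
\end{lemma}

\begin{proof}
\emph{Step 1: a common formula for the phases.} Apply \eqref{dir} to the
central direction of $\cC$, with $Q=\Lambda^\gamma$. We work in
$u_k$-coordinates for the resulting $k$. For $\xi\in\cC$ write
$\xi=la+\xi^\perp$ and $\xi^\perp/l=w=\eps\omega$ with $\eps\ge0$. Apply Lemma
\ref{tilt} with $s=2r$, $\sigma=1$, $\rho=0$ and $N=\Lambda^{\gamma/2n}$. Then
\begin{equation}\label{scales}
\eps\le C\eps_*/N,\qquad 1/\eps_*\le C\Lambda^{2\gamma},\qquad
N^{-r/2}\le\Lambda^{-6}.
\end{equation}

If $w=0$, then $S_\xi=lt$. Let $w\ne0$, and let $k'$ be the primitive vector in
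the direction of $\xi$. By \eqref{gap} and \eqref{scales} we have
$cN\le|k'|\le H\Lambda$. The functions $u_\xi$ and $((a+w)\cdot x+v)/|a+w|$
have the same direction, and both satisfy $|E|_r=O(\Lambda^{-6})$. Consider
their difference in $u_\xi$-coordinates. By Lemma \ref{comp} its gradient along
the leaves is $O(\Lambda^{-3})$ in $C^{r-n}$. By \eqref{gap} for $k'$, its
nonresonant part is then $O(\Lambda^{-2})$ in $C^{r/2}$. Its other nonzero
frequencies are multiples of $k'$. Since the difference is bounded in
$C^{r+2}$, they contribute $O(N^{-r/2})$ in $C^{r/2}$. Hence
\begin{equation}\label{phase1}
S_\xi=l\,(t+w\cdot x+v)+\text{const}+O(\Lambda^{-1})\quad\text{in }C^{r/2}.
\end{equation}
The constants only multiply $\ee(S_\xi)$ by numbers of modulus one. This does
not affect the claim, and we drop them.

Put $\Theta_0=t+v_0(t;\omega)$, $\Theta_1=v_1(t;\omega)$ and
$\Theta(t;w)=\Theta_0+\eps\Theta_1$. Let $W(x;w)$ be the remainder of the first
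order Taylor expansion of $v$ in $\eps$. When $\xi^\perp=0$ we put $\Theta_0=t$
and $\Theta_1=W=v=0$. By Lemma \ref{tilt}(iii),
\[
t+v=\Theta(t;w)+w\cdot\chi+W+O(\Lambda^{-2})\quad\text{in }C^{r/2}.
\]
Cauchy's estimates give $\Theta_0-t=O(\eta)$ and $\Theta_1=O(1/\eps_*)$, also
after differentiation in $\omega$. They further give
\begin{equation}\label{W}
\partial_w^jW=O(\eps^{2-j}/\eps_*^2),\qquad
D\partial_w^jW=O(\eps^{2-j}/\eps_*)\qquad(0\le j\le2).
\end{equation}
These bounds hold in $C^{2r}$ with respect to $x$.

\emph{Step 2: a change of coordinates.} Fix $\xi_0\in\cC$, with corresponding
$w_0$ and $\omega_0$. Then $|w-w_0|\le3H\vartheta$ on $\cC$. If
$|w_0|\le6H\vartheta$, put $\theta=t$ and $y=x^\perp+\chi$, and note that
$W=O(\vartheta^2/\eps_*^2)$. Otherwise $\eps$ is comparable to $|w_0|$ on the
ball $|w-w_0|\le3H\vartheta$. In this case define $\theta(x)$ and $Z$ by
\begin{align*}
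\Theta_0(\theta;\omega_0)&=\Theta_0(t;\omega_0)+(W-w\cdot\partial_wW)(x;w_0),\\
Z(x;w)&=\Theta(t;w)-\Theta(\theta;w)+W(x;w).
\end{align*}
By \eqref{W} we have $\theta-t=O(\eps^2/\eps_*^2)$ and
$D\theta=O(\eps^2/\eps_*)$. Each $w$-derivative of $\Theta$ costs a factor
$1/\eps$, so $Z$ satisfies \eqref{W} as well, in $C^{r+1}$. The operator
$1-w\cdot\partial_w$ takes $\Theta$ to $\Theta_0$. So the definition of
$\theta$ says that $Z=w\cdot\partial_wZ$ at $w_0$. By Taylor's formula,
\[
Z(x;w)=w\cdot\partial_wZ(x;w_0)+O(\vartheta^2/\eps_*^2).
\]
We put $y=x^\perp+\chi+\partial_wZ(x;w_0)$. In both cases \eqref{scales} and
\eqref{phase1} yield
\begin{equation}\label{phase2}
S_\xi=\tilde S_\xi+O(\Lambda^{6\gamma-1})\ \text{ in }C^{r/2},\qquad
\tilde S_\xi=l\,\Theta_0(\theta;\omega)+|\xi^\perp|\Theta_1(\theta;\omega)
+\xi^\perp\cdot y .
\end{equation}

The map $\Psi(x)=\theta a+y$ differs from the identity by a periodic map. In
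$C^r$ we have, as $\Lambda\to\infty$,
\begin{equation}\label{jac}
\partial\theta=1+o(1),\quad D\theta=o(\eps_*),\quad
\partial y=O(1/\eps_*),\quad Dy=I+O(\eta)+o(1).
\end{equation}
So $\det d\Psi$ is close to $1$ in $C^r$, and $\Psi$ is a diffeomorphism
of $T$.

\emph{Step 3: orthogonality.} Primes will denote $\theta$-derivatives. By
\eqref{phase2},
\[
du_\xi=\frac{\Theta_0'}{|a+w|}
\Big(d\theta+\frac{\eps\Theta_1'\,d\theta+w\cdot dy}{\Theta_0'}\Big)
+O(\Lambda^{-1}).
\]
The fraction in the parentheses is homogeneous of degree one in $w$. It is
$o(1)$, and its Lipschitz constant in $w$ is $O(1/\eps_*)$. Freezing the
parentheses and $|a+w|$ at $w_0$, we obtain a function $h$, independent of
$\xi$ and close to $1$ in $C^r$, such that
\begin{equation}\label{model}
|Y_\xi-\tilde Y_\xi|_0=O(\Lambda^{6\gamma-1}),\qquad
\tilde Y_\xi=h\,\Theta_0'(\theta;\omega)\,\ee(\tilde S_\xi).
\end{equation}

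The formulas for $\tilde S_\xi$ and $\tilde Y_\xi$ make sense for all
$\xi\in\Gamma$, with $\omega=\xi^\perp/|\xi^\perp|$. In the coordinates
$(\theta,y)$, the frequencies of $\ee(\tilde S_\xi)$ and of
$\Theta_0'\ee(\tilde S_\xi)$ lie in $\xi+\ZZ k$. On such a coset $\xi^\perp$ is
constant. The substitution $\theta\mapsto\Theta_0$ shows that the
$\ee(\tilde S_\xi)$ of one coset form an orthonormal basis, for the weight
$\Theta_0'$, of the functions with frequencies in this coset. Consequently,
with $\beta=\det d\Psi/h$, the families $(\tilde Y_\xi)$ and
$(\beta\,\ee(\tilde S_\xi))$ are dual Riesz bases of $L^2(T)$, with uniform
bounds.

Regard the families $(Y_\xi)$ and $(\beta\,\ee(S_\xi))$, $\xi\in\cC$, as
operators $\ell^2(\cC)\to L^2(T)$. By \eqref{phase2} and \eqref{model} they
differ from their models by
$O(\Lambda^{6\gamma-1}|\cC|^{1/2})=O(\Lambda^{-1/4})$ in Hilbert--Schmidt norm.
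The lemma follows. We return to the original coordinates by treating $\beta$ as
a function and $h$ as a density.
\end{proof}

\begin{proposition}\label{right}
Consider a $K$-system and a number $N\ge C$. Let $d_\xi$, $0<|\xi|\le K$,
satisfy $d_{-\xi}=\overline{d_\xi}$ and $|d_\xi|\le\delta$, and let $d_\xi=0$
for $|\xi|>N$. Then there is a real trigonometric polynomial $\mu$ of degree at
most $CN$ with
\[
|\mu|_0\le CN^{2n}\delta,\qquad
|\cR_\xi\mu-d_\xi|\le CN^{-10}\delta\quad(0<|\xi|\le K).
\]
\end{proposition}

\begin{proof}
Let $\Lambda_0$ be a large power of $2$. For each power $\Lambda\ge\Lambda_0$
of $2$, choose a maximal $\vartheta$-separated set of unit vectors, and take
the cells of scale $\Lambda$ and size $4$ around them. Each $\xi$ lies in a
bounded number of these cells. To $\xi'$ with $\Lambda\le|\xi'|<2\Lambda$
assign a cell $\cC(\xi')$ of scale $\Lambda$ whose center is within $\vartheta$
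of $\xi'/|\xi'|$. Put $X_{\xi'}=\beta\,\ee(S_{\xi'})$, with the function
$\beta$ of this cell. For $|\xi'|<\Lambda_0$ put $X_{\xi'}=\ee(S_{\xi'})$ and
$\cC(\xi')=\{|\xi|<2\Lambda_0\}$. Let $M_{\xi\xi'}=\cR_\xi X_{\xi'}$. We claim
that
\begin{equation}\label{far}
|M_{\xi\xi'}|\le C\max(|\xi|,|\xi'|)^{-2n-10}\qquad\text{if }\xi\notin\cC(\xi').
\end{equation}

If $|\xi-\xi'|\ge\frac12c_0\max(|\xi|,|\xi'|)$, the derivative of
$S_{\xi'}-S_\xi$ in the direction of $\xi'-\xi$ is $|\xi-\xi'|(1+O(\eta))$ in
$C^r$. Then $r$ integrations by parts give \eqref{far}. Otherwise the distance
between the two directions lies between $\vartheta$ and $c_0$. Use
$u_\xi$-coordinates and apply Lemma \ref{comp} to $u_\xi$ and $u_{\xi'}$. The
derivative in the direction of $w$ annihilates $S_\xi$. It takes $S_{\xi'}$ to
$|\xi'||w|$ times a function that is at least $1/4$ and is bounded in
$C^{r-n}$. Each of $r-n$ integrations by parts gains a factor
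$\Lambda^{-\gamma}$, and \eqref{far} follows again.

The entries in \eqref{far} with $\max(|\xi|,|\xi'|)\ge Q$ form a matrix of
Hilbert--Schmidt norm $O(Q^{-n-10})$. The remaining entries with
$|\xi'|<\Lambda_0$ differ from those of the identity by at most
$C(\Lambda_0)\eta$. With Lemma \ref{local} and the bounded overlap we obtain
\[
\|M-I\|\le C\Lambda_0^{-1/4}+C(\Lambda_0)\eta\le\tfrac12 ,
\]
if we choose first $\Lambda_0$ and then $\eta$.

Let $\alpha=M^{-1}d$, so that $\|\alpha\|\le CN^n\delta$. Let $m(Q)$ be the
$\ell^2$-norm of the part of $\alpha$ with $|\xi|>Q$. For $Q\ge N$, the
equation $\alpha=d-(M-I)\alpha$ and the same estimates give
\[
m(Q)\le CQ^{-1/4}m(Q/4)+CQ^{-n-10}\|\alpha\| .
\]
Applying this $4(n+10)$ times we find $m(C_1N)\le CN^{-10}\delta$, with a
constant $C_1$. So $\sum_{|\xi'|\le C_1N}\alpha_{\xi'}X_{\xi'}$ satisfies the
two required inequalities. For $|\zeta|>2C_1N$, integration by parts shows that
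each $X_{\xi'}$ in this sum has Fourier coefficient $O(|\zeta|^{-r})$ at
$\zeta$. We may therefore truncate the sum at degree $2C_1N$. Finally we take
the real part, which is allowed since $Y_{-\xi}=\overline{Y_\xi}$.
\end{proof}

\section{The Newton step and proof of Theorem \ref{A}}

\begin{lemma}\label{newton}
Let $\kappa\ge2$. There are $c_2,C_2,m_0>0$ such that the following holds for
all small $\rho$. Let $K=\rho^{-\kappa}$. Suppose that $g$ and $u_k=-u_{-k}$,
$|k|\le K$, satisfy
\[
|g-g_0|_{R,\rho}\le\eta,\qquad|\varphi_k|_{R,\rho}\le\eta,\qquad
|E(g,u_k)|_{0,\rho}\le\delta\le\rho^{m_0}.
\]
Then there are real periodic functions $\mu$ and $\psi_k=-\psi_{-k}$ with
\[
|\mu|_{0,c_2\rho},\ |\psi_k|_{0,c_2\rho}\le\rho^{-C_2}\delta,\qquad
\big|E\big((1+\mu)^{2/(n-1)}g,\,u_k+\psi_k\big)\big|_{0,c_2\rho}\le\rho\,\delta .
\]
\end{lemma}

\begin{proof}
If $m_0$ is large, Cauchy's estimates show that the data form a $K$-system. Put
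\[
d_\xi=-\frac1{2\pi i|\xi|}\int_TE(g,u_\xi)\,\ee(-S_\xi)\,dx .
\]
In $u_\xi$-coordinates the integral is a Fourier coefficient, so
$|d_\xi|\le C\delta e^{-\pi\rho|\xi|}$. Take $N=4\rho^{-1}\log(1/\rho)$ and
apply Proposition \ref{right} to the $d_\xi$ with $|\xi|\le N$. We obtain $\mu$
with $|\cR_\xi\mu-d_\xi|\le C\rho^{10}\delta$ for all $0<|\xi|\le K$. Since
$\mu$ has degree at most $CN$, we have $|\mu|_{0,\rho}\le\rho^{-C}\delta$.

Fix $k$, pass to $u_k$-coordinates, and put
$G=\dv\big((1+\mu)F_p(x,du_k)\big)$. Then $G$ has mean zero, and
$|\hat G(\xi)|\le\rho^{-C}\delta e^{-c\rho|\xi|}$ for all $\xi$. If $\xi$ is a
positive multiple of $k$, integration by parts and Euler's identity give
\[
\hat G(\xi)=2\pi i|\xi|\,(\cR_\xi\mu-d_\xi).
\]
We use this formula for $|\xi|\le\rho^{-2}$ and the exponential bound for
larger $\xi$. As $G$ is real, we get $|\hat G(\xi)|\le C\rho^8\delta$ on all of
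$\ZZ k$. A weighted geometric mean of the two bounds gives
$|\hat G(\xi)|\le\rho^7\delta e^{-c\rho|\xi|}$ on $\ZZ k$, with a smaller $c$.
Hence $|\Pi G|_{0,c\rho}\le C\rho^6\delta$, after decreasing $c$ again.

By \eqref{eq}, the linearization of $E(g,\cdot)$ at $u_k$ is
$\psi\mapsto D\cdot(\cA_0D\psi)$. With $\cL$ as in \eqref{cell}, the function
\[
\psi_k=|D|^{-1}\cL^{-1}|D|^{-1}G
\]
solves $D\cdot(\cA_0D\psi_k)=\Pi G-G$. In the algebra norm with $s=0$ and width
$c\rho$ it is at most $CK^2\rho^{-C}\delta$. The new error is the sum of
$\Pi G$ and of terms that are at least quadratic in $\mu$, $\psi_k$ and their
first two derivatives. On a strip of width $c_2\rho$, in the original
coordinates, it is at most $C\rho^6\delta+\rho^{-C}\delta^2$, where now $C$
depends on $\kappa$. This is at most $\rho\delta$ if $m_0$ is large.
\end{proof}

We now alternate this lemma with Lemma \ref{tilt}, which supplies new
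directions.

\begin{proof}[Proof of Theorem \ref{A}]
Put $R'=R+n+2$. Choose $C_0$ with the following property: if $|g-g_0|_{R'}$ and
$|\varphi|_1$ are small on a strip, and $|\varphi|_{R'}\le Q^{n+3}$ there with
$Q$ large, then in $u$-coordinates $|g-g_0|_{R'-1}\le Q^{C_0}$ on half that
strip. Let $\kappa=n(C_0+3)$. Take $c_2<1$, $C_2$ and $m_0$ from Lemma
\ref{newton}, with $m_0\ge C_2+R'+4$. For a small $\rho_0$, which is chosen
after all these constants and after $\eta$, put
\[
\rho_j=\rho_0(c_2/100)^j,\qquad K_j=\rho_j^{-\kappa}.
\]
Let $\bar g_j$ be the Fourier truncation of $\bar g$ at degree $1/\rho_j$. For
every $m$,
\begin{equation}\label{smooth}
|\bar g_{j+1}-\bar g_j|_{1,\rho_{j+1}}\le C_m\,\rho_j^m\,|\bar g-g_0|_{m+n+2}.
\end{equation}
The neighborhood $\mathcal U$ is chosen last. In particular we may assume
$|\bar g_j-g_0|_{R',\rho_j}\le\rho_0^{m_0+1}$ for all $j$.

At stage $j$ we construct a metric $g_j=f_j\bar g_j$, with $f_j$ a function,
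and functions $u_k^j$ for the primitive $k$ with $|k|\le K_j$. We always treat
one of $\pm k$ and put $u^j_{-k}=-u^j_k$. Let $i(k)$ be the least $i$ with
$|k|\le K_i$. The following will hold.
\begin{enumerate}
\item[(a)] $|E(g_j,u_k^j)|_{0,\rho_j}\le\delta_j\le\rho_j^{m_0}$.
\item[(b)] On the strip of width $c_2\rho_j$, the functions $f_{j+1}-f_j$ and
$u_k^{j+1}-u_k^j$ are at most $C\rho_j^{-C_2}\delta_j$.
\item[(c)] If $i=i(k)$, then
$|\varphi_k^i|_{R,2\rho_i}\le2(\rho_0+\dots+\rho_{i-1})$.
\end{enumerate}
By Cauchy's estimates, the increments in (b) have $C^{R'}$-norm at most
$\rho_j^3$ on half the strip. So, on the strips in use, we always have
$|g_j-g_0|_{R'}\le\rho_0^2$ and, with $i=i(k)$,
\begin{equation}\label{tree}
|\varphi_k^j|_R\le2(\rho_0+\dots+\rho_{i-1})+\rho_i^2\le\eta,\qquad
|\varphi_k^j|_{R'}\le
\begin{cases}\rho_0^2&\text{if }i=0,\\ \rho_i^{-n-3}&\text{if }i\ge1.\end{cases}
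\end{equation}
We start with $f_0=1$, $\varphi_k^0=0$ and $\delta_0=\rho_0^{m_0}$.

Given stage $j$, apply Lemma \ref{newton}. It yields
$f_{j+1}=(1+\mu)^{2/(n-1)}f_j$ and the $u_k^{j+1}$ with $|k|\le K_j$. They
satisfy (b), and their errors for the metric $f_{j+1}\bar g_j$ are at most
$\rho_j\delta_j$.

Next let $k'$ be primitive with $K_j<|k'|\le K_{j+1}$. By \eqref{dir} there is
a primitive $k$ with $|k|\le K_j$ such that $k'$ is a positive multiple of
$a+\eps\omega$, where $a=k/|k|$ and $0<\eps|k|\le\rho_j^{C_0+3}$. Let $i=i(k)$.
In $u_k^{j+1}$-coordinates, apply Lemma \ref{tilt} to $f_{j+1}\bar g_j$, with
$s=R$, $\rho=c_2\rho_j/4$ and $N=\rho_j^{-2}$.

If $i=0$, take $\sigma=1$. Then $\tau\le C\rho_0^2$, and so
$|v|_{R,\rho}\le C\rho_0^2$. If $i\ge1$, take $\sigma^R=\rho_i^{C_0+1}$. Then
\eqref{norms} and \eqref{tree} give $\tau\le C(\eta+\rho_i)$, so the lemma
applies. Since $|k|>K_{i-1}\ge\rho_i^{-C_0-3}$, we obtain
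\[
|v|_{R,\rho}\le C\rho_i^{-C_0-1}\big(|k|^{-1}+\eps|k|\big)\le C\rho_i^2 .
\]
Define $u_{k'}^{j+1}=((a+w)\cdot x+v)/|a+w|$. In the original coordinates its
periodic part is $(\varphi_k^{j+1}+v\circ\Phi)/|a+w|$. By \eqref{tree},
\[
|\varphi_{k'}^{j+1}|_{R,2\rho_{j+1}}\le2(\rho_0+\dots+\rho_{i-1})+C\rho_i^2
\le2(\rho_0+\dots+\rho_j),
\]
which is (c). By Lemma \ref{tilt}(ii), the error of $u^{j+1}_{k'}$ exceeds that
of $u_k^{j+1}$ by at most $\exp(-\rho_j^{-1/2})$.

Finally we replace $\bar g_j$ by $\bar g_{j+1}$. All errors are then at most
\[
\delta_{j+1}=\rho_j\delta_j+\exp(-\rho_j^{-1/2})
+C|\bar g_{j+1}-\bar g_j|_{1,\rho_{j+1}} .
\]
The ratio $\rho_{j+1}/\rho_j$ is fixed. So \eqref{smooth} gives
$\delta_{j+1}\le\rho_{j+1}^{m_0}$, if $\rho_0$ and $\mathcal U$ are small. This
completes the induction.

The same recursion and \eqref{smooth} show that $\delta_j=O(\rho_j^m)$ for
every $m$. By (b) and Cauchy's estimates, $f_j$ and each $u_k^j$ converge in
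$C^\infty$. The limits $g=f\bar g$ and $u_k$ satisfy $E(g,u_k)=0$, together
with $|g-g_0|_R\le\eta$ and $|\varphi_k|_R\le\eta$. The map $|k|u_k$ descends
to a fibration $T\to\RR/\ZZ$ in the class $k$, so $g$ is totally foliated. For
an irrational direction $b$, let $k/|k|\to b$ and take a $C^{R-1}$-limit of a
subsequence of the $\varphi_k$.
\end{proof}

\section{The stable norm and proof of the corollaries}

From now on $g$ and $u_b$ are those just constructed. Let $\nu_b$ be the unit
normal field of the level sets of $u_b$. At every point $x$,
\begin{equation}\label{bilip}
c|b-b'|\le|\nu_b(x)-\nu_{b'}(x)|\le C|b-b'| .
\end{equation}
For $|b-b'|\le c_0$ this is Lemma \ref{comp} with $\delta=0$. For the other
pairs it holds because $\nu_b=b+O(\eta)$.

\begin{proof}[Proof of Corollary \ref{C}]
By \eqref{bilip}, the map $b\mapsto\nu_b(x)$ is a continuous injection between
spheres of the same dimension, hence a homeomorphism. By Lemma \ref{comp}, the
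directions $b$ and $-b$ give the same foliation. This proves the first claim.

Identify $H_{n-1}(T,\RR)$ with $H^1(T,\RR)=\RR^n$ by Poincar\'e duality. The
form $du_b$ defines a closed current in the class $b$, of mass
$\int|du_b|\,d\!\vol$. It is calibrated by the closed form
$\iota_{\nu_b}d\!\vol$. So its mass equals $\|b\|$, cf.~\cite{Fe}. Let $\ell_b$
be the linear function on homology defined by this calibration. For unit
vectors $b$ and $b'$,
\[
\|b'\|-\ell_b(b')=\frac12\int_T|\nu_b-\nu_{b'}|^2\,|du_{b'}|\,d\!\vol .
\]
By \eqref{bilip} this lies between $c|b-b'|^2$ and $C|b-b'|^2$. The lower bound
gives uniform convexity. The upper bound shows that the convex function
$\|\cdot\|$ is of class $C^{1,1}$ away from the origin.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
Let $U\subset T$ be a small closed ball. Choose $\bar g\in\mathcal U$ equal to
$g_0$ outside $U$, and not conformally flat near any point of $\partial U$.
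This is achieved by small perturbations in disjoint balls that accumulate at
all of $\partial U$. A Killing field of $g$ is a conformal field of $g_0$ on
$T\setminus U$. By Liouville's theorem its lift is polynomial there, and being
periodic it is constant. Its flow preserves $T\setminus U$, which is a
component of the conformally flat locus. So the constant vector is tangent to
$\partial U$ everywhere, and is zero. A Killing field that vanishes on an open
set vanishes identically.

For the second claim, write the germ as $g_1(x)$ with $g_1(0)=g_0$. Let $\pi$
be a cutoff function equal to $1$ near $0$. For small $\lambda$, the metric
$g_0+\pi(x)(g_1(\lambda x)-g_0)$ lies in $\mathcal U$, and Theorem \ref{A}
applies to it.
\end{proof}

\section{A left inverse and proof of Theorem \ref{B}}

The metric $g$ and the $u_k$ form a $K$-system for every $K$. We first show
that a function is controlled by its integrals over the closed leaves.

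\begin{proposition}\label{left}
There is $C_3$, depending only on $n$, such that every $\mu$ of mean zero
satisfies
\[
\|\mu\|_{L^2}\le C\sup_{\xi\ne0}|\xi|^{C_3}|\cR_\xi\mu| .
\]
\end{proposition}

\begin{proof}
Let $\zeta_0\in\Gamma$, with $\Lambda=|\zeta_0|$ large. We will expand
$\ee(\zeta_0\cdot x)$ in the $Y_\xi$. Call an error \emph{negligible} if it is
$O(\Lambda^{-p})$ in $L^2$, where $p\to\infty$ as $r\to\infty$. We use only
directions $b=\xi_0/|\xi_0|$ with $\xi_0\in\Gamma$ and $|\xi_0|=\Lambda+O(1)$.
They are $O(1/\Lambda)$-dense in the sphere. Let $V_b(\Omega,H)$ be the span of
the functions that in $u_b$-coordinates are exponentials $\ee(\zeta\cdot x)$
with
\[
\Lambda/H\le\zeta\cdot b\le H\Lambda,\qquad|\zeta-(\zeta\cdot b)b|\le\Omega .
\]
The phase of such an exponential is
\begin{equation}\label{S}
S=(\zeta\cdot b)\,u_b+(\text{a linear function of slope at most }\Omega).
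\end{equation}

\emph{Step 1: narrowing.} Let $\Lambda^\gamma\le\Omega\le\Lambda^{2/3}$, and
let $S$ be as in \eqref{S}. Cut $\ee(S)$ into pieces by a partition of unity of
scale $\Omega^{-1/2}$. Consider the piece centered at $x_0$. By Corollary
\ref{C} and \eqref{bilip} we can choose $b'$ such that $du_{b'}(x_0)$ makes an
angle $O(1/\Lambda)$ with $dS(x_0)$, and then $|b-b'|=O(\Omega/\Lambda)$. In
$u_{b'}$-coordinates, Lemma \ref{comp} gives $|DS|_{r-n}=O(\Omega)$. Since
$DS(x_0)=O(1)$, we have $DS=O(\Omega^{1/2})$ on the support of the piece. So
the $j$-th derivatives of the piece along the leaves are $O(\Omega^{j/2})$, for
$j\le r-n$. Together with integration by parts across the leaves, this shows
that the piece lies in $V_{b'}(\Omega^{2/3},2H)$, up to a negligible error.

The same argument applies to $S=\zeta_0\cdot x$ with $\Omega=\Lambda$, where
the bound for $DS$ is trivial. We start there and repeat the argument a number
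of times that depends only on $n$. Up to a negligible error,
$\ee(\zeta_0\cdot x)$ is then a sum of elements of spaces
$V_b(H\Lambda^\gamma,H)$. The sum of their norms is $O(\Lambda^{C_4})$, where
$H$ and $C_4$ depend only on $n$.

\emph{Step 2: expansion in a cell.} Let $f\in V_b(H\Lambda^\gamma,H)$ have norm
$1$. We claim that, up to a negligible error,
\begin{equation}\label{expand}
f=\sum_{\xi\in\cC}\alpha_\xi Y_\xi+f',\qquad\|\alpha\|=O(1),\quad
f'\in V_b(H'\Lambda^\gamma,H'),\quad\|f'\|_{L^2}=O(\Lambda^{-1/4}).
\end{equation}
Here $\cC$ is the cell around $b$ of a size $H_1$ much larger than $H^2$, and
$H'$ depends only on $H_1$.

We use the notation of the proof of Lemma \ref{local}, with the vector $\xi_0$
that defines $b$. Expand $f$ in the Riesz basis
$(\tilde Y_\xi)_{\xi\in\Gamma}$. The coefficient at $\xi$ is a combination of
integrals of $\beta\,\ee(S-\tilde S_\xi)$, with $S$ as in \eqref{S}. By
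\eqref{phase2},
\[
dS=\frac{\zeta\cdot b}{|\xi_0|}\,d\tilde S_{\xi_0}+O(H\Lambda^\gamma)
\quad\text{in }C^{r/2-1}.
\]
By \eqref{jac}, the vector fields $\partial_y$ and $\eps_*\partial_\theta$ are
bounded in $C^r$. Let $\xi=la+\xi^\perp\notin\cC$ and put
$Q=\max(|l|,\Lambda)$. We integrate by parts along one of three fields.
\begin{itemize}
\item If $|\xi^\perp|\ge N^{-1/2}\eps_*Q$, use $\omega\cdot\partial_y$. It
takes $\tilde S_\xi$ to $|\xi^\perp|$. By \eqref{scales} it takes $S$ to
$o(|\xi^\perp|)$.
\item Otherwise, if $l\notin[\Lambda/4H,4H\Lambda]$, use
$\eps_*\partial_\theta$. It takes $\tilde S_\xi-S$ to a function of size
comparable to $\eps_*Q$.
\item In the remaining case $w=\xi^\perp/l$ satisfies $w=o(\eps_*)$ and
$|w-w_0|\ge H_1\vartheta/2$. Let $e$ be the unit vector along $w-w_0$, and use
\[
e\cdot\partial_y-\frac{e\cdot w_0}{\Theta'(\theta;w_0)}\,\partial_\theta .
\]
This field annihilates $\tilde S_{\xi_0}$, so it takes $S$ to
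$O(H\Lambda^\gamma)$. It takes $\tilde S_\xi$ to
\[
l\,\Theta'(\theta;w)\;e\cdot
\Big(\frac w{\Theta'(\theta;w)}-\frac{w_0}{\Theta'(\theta;w_0)}\Big).
\]
The map $w\mapsto w/\Theta'(\theta;w)-w$ has Lipschitz constant $O(\eta)+o(1)$.
So this expression is comparable to $l|w-w_0|\ge H_1\Lambda^\gamma/8H$, and it
dominates the contribution of $S$.
\end{itemize}
In each case the upper bounds hold in $C^{r/2-1}$. Hence the terms with
$\xi\notin\cC$ have a negligible sum.

In the other terms we replace $\tilde Y_\xi$ by $Y_\xi$. By the
Hilbert--Schmidt bound in Lemma \ref{local}, the remainder
$f-\sum_\cC\alpha_\xi Y_\xi$ has norm $O(\Lambda^{-1/4})$. In
$u_b$-coordinates, Lemma \ref{comp} gives $|DS_\xi|_{r-n}=O(\Lambda^\gamma)$
for $\xi\in\cC$. By integration by parts, each of these $Y_\xi$ lies in
$V_b(H'\Lambda^\gamma,H')$ up to a negligible error. So does the remainder,
which proves \eqref{expand}.

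\emph{Step 3: conclusion.} Apply \eqref{expand} at least $4(C_4+n)$ times to
each piece from Step 1. If $r$ is large in terms of $n$, we obtain
\[
\ee(\zeta_0\cdot x)=\sum_{c\Lambda\le|\xi|\le C\Lambda}\alpha_\xi Y_\xi
+O(\Lambda^{-n}),\qquad\sum|\alpha_\xi|\le C\Lambda^{C_4+n}.
\]
Let $C_3=C_4+2n$, and let $\mathcal N$ be the supremum in the statement. Then
\[
|\hat\mu(\zeta)|\le C|\zeta|^{-n}\big(\mathcal N+\|\mu\|_{L^2}\big)
\qquad\text{for }|\zeta|\ge\Lambda_1,
\]
where $\Lambda_1$ is a large constant. For $0<|\zeta|<\Lambda_1$ we have
$|\hat\mu(\zeta)-\cR_\zeta\mu|\le C(\Lambda_1)\eta\|\mu\|_{L^2}$. Choose first
$\Lambda_1$ and then $\eta$. Parseval's identity gives
$\|\mu\|_{L^2}\le C\mathcal N+\frac12\|\mu\|_{L^2}$.
\end{proof}

The remaining argument needs no bounds for the foliations of the competing
metric.

\begin{proof}[Proof of Theorem \ref{B}]
After scaling, $g'=(1+\mu)^{2/(n-1)}g$, where $\mu$ has mean zero and
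$|\mu|_r\le C\eta$. Fix a primitive $k$ and use $u_k$-coordinates. We pass to
the cyclic cover $\Sigma\times\RR$ of $T$ defined by $k$. Here $\Sigma$ is a
flat torus of volume $|k|$ and diameter at most $C|k|$. Let $A(t)$ be the
$g'$-area of $\Sigma_t=\Sigma\times\{t\}$. The fibers of the minimal fibration
of $g'$ in the class $k$ are calibrated. So they have a common area $A_0$, and
$A_0\le A(t)$ for all $t$.

Fix $t$. For a lifted fiber $\Sigma'$ and $y\in\Sigma$, let $d(y)$ be the
signed length of the part of $\{y\}\times\RR$ that lies between $\Sigma_t$ and
$\Sigma'$. By continuity we can choose $\Sigma'$ so that $d$ has mean zero. Let
$\nn$ be the Euclidean unit normal of $\Sigma'$, and put
$I=\int_{\Sigma'}|\nn-a|^2$. The total variation of $d$ is at most
$\int_{\Sigma'}|\nn^\perp|\le C(|k|I)^{1/2}$. By the Poincar\'e inequality,
\[
\int_\Sigma|d|\le C|k|^{3/2}I^{1/2}.
\]

The field $X=F_p(x,a)$ is divergence free, and
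$F(x,\nn)\ge X\cdot\nn+c|\nn-a|^2$. Hence
\[
A_0-A(t)\ge cI+\int_{\Sigma'}\mu\,X^\perp\cdot\nn
+\Big(\int_{\Sigma'}\mu F(x,a)\,a\cdot\nn-\int_{\Sigma_t}\mu F(x,a)\Big).
\]
The first integral is at most $C|\mu|_0(|k|I)^{1/2}$ in absolute value. We
estimate the parentheses line by line, using the area formula. A vertical line
that meets $\Sigma'$ once contributes at most $C|\mu|_1|d(y)|$. On almost every
other line, at least a third of the crossings have $a\cdot\nn<0$. These lines
contribute at most $C|\mu|_0I$ in total. Since $|\mu|_1$ is small, we conclude
that
\[
0\le A(t)-A_0\le C|\mu|_1|k|^{3/2}I^{1/2}-\tfrac12cI\le C|k|^3|\mu|_1^2 .
\]

The $g$-area of $\Sigma_t$ does not depend on $t$. So, for a positive multiple
$\xi$ of $k$,
\[
|\cR_\xi\mu|=\Big|\int_0^{1/|k|}\big(A(t)-A_0\big)\,\ee(-|\xi|t)\,dt\Big|
\le C|\xi|^2|\mu|_1^2 .
\]
Integration by parts also gives $|\cR_\xi\mu|\le C|\xi|^{-r}$. For large $r$,
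these two bounds, Proposition \ref{left} and interpolation between $L^2$ and
$C^r$ yield
\[
\|\mu\|_{L^2}\le C|\mu|_1^{3/2}\le C\|\mu\|_{L^2}^{5/4}.
\]
As $\|\mu\|_{L^2}\le C\eta$, this forces $\mu=0$ when $\eta$ is small.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMN} Ambrozio, L.; Marques, F. C.; Neves, A. Riemannian metrics on the
sphere with Zoll families of minimal hypersurfaces. arXiv:2112.01448.

\bibitem{AB} Auer, F.; Bangert, V. Differentiability of the stable norm in
codimension one. \emph{Amer. J. Math.} \textbf{128} (2006), 215--238.

\bibitem{Ba1} Bangert, V. Geodesic rays, Busemann functions and monotone twist
maps. \emph{Calc. Var.} \textbf{2} (1994), 49--63.

\bibitem{Ba2} Bangert, V. Minimal foliations and laminations.
\emph{Proceedings of the International Congress of Mathematicians (Z\"urich,
1994)}, 453--464. Birkh\"auser, Basel, 1995.

\bibitem{BK1} Bangert, V.; Katz, M. Stable systolic inequalities and cohomology
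products. \emph{Comm. Pure Appl. Math.} \textbf{56} (2003), 979--997.

\bibitem{BK2} Bangert, V.; Katz, M. An optimal Loewner-type systolic inequality
and harmonic one-forms of constant norm. \emph{Comm. Anal. Geom.} \textbf{12}
(2004), 703--732.

\bibitem{BF} Bounemoura, A.; Fischler, S. A Diophantine duality applied to the
KAM and Nekhoroshev theorems. \emph{Math. Z.} \textbf{275} (2013), 1135--1167.

\bibitem{BI} Burago, D.; Ivanov, S. Riemannian tori without conjugate points
are flat. \emph{Geom. Funct. Anal.} \textbf{4} (1994), 259--269.

\bibitem{CL} Caffarelli, L.; de la Llave, R. Planelike minimizers in periodic
media. \emph{Comm. Pure Appl. Math.} \textbf{54} (2001), 1403--1441.

\bibitem{CGN} Chambolle, A.; Goldman, M.; Novaga, M. Plane-like minimizers and
differentiability of the stable norm. \emph{J. Geom. Anal.} \textbf{24} (2014),
1447--1489.

\bibitem{EG} Evans, L. C.; Gomes, D. Effective Hamiltonians and averaging for
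Hamiltonian dynamics I. \emph{Arch. Ration. Mech. Anal.} \textbf{157} (2001),
1--33.

\bibitem{Fe} Federer, H. Real flat chains, cochains and variational problems.
\emph{Indiana Univ. Math. J.} \textbf{24} (1974), 351--407.

\bibitem{Gu} Guillemin, V. The Radon transform on Zoll surfaces.
\emph{Adv. Math.} \textbf{22} (1976), 85--119.

\bibitem{Ho} Hopf, E. Closed surfaces without conjugate points.
\emph{Proc. Nat. Acad. Sci. U.S.A.} \textbf{34} (1948), 47--51.

\bibitem{Lo} Lochak, P. Canonical perturbation theory via simultaneous
approximation. \emph{Russian Math. Surveys} \textbf{47} (1992), no.~6, 57--133.

\bibitem{MNS} Marques, F. C.; Neves, A.; Sun, A. Rigidity and non-rigidity of
the stable norm on $T^n$. arXiv:2608.15376.

\bibitem{Mo1} Moser, J. A rapidly convergent iteration method and non-linear
partial differential equations I, II. \emph{Ann. Scuola Norm. Sup. Pisa}
\textbf{20} (1966), 265--315 and 499--535.

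\bibitem{Mo2} Moser, J. Minimal solutions of variational problems on a torus.
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} \textbf{3} (1986),
229--272.

\bibitem{Mo3} Moser, J. A stability theorem for minimal foliations on a torus.
\emph{Ergodic Theory Dynam. Systems} \textbf{8}$^*$ (1988), 251--281.

\bibitem{Ng} Nguyen, H. Minimal foliations, codimension-one stable norms, and a
question of Bangert. arXiv:2608.18428.

\bibitem{Se} Senn, W. Differentiability properties of the minimal average
action. \emph{Calc. Var.} \textbf{3} (1995), 343--384.

\end{thebibliography}

\end{document}
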